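# The Gelfand–Kirillov conjecture for simple Lie algebras holds only in type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathfrak g$ be a simple Lie algebra over an algebraically closed field $k$ of characteristic zero. We prove that the skew field of fractions of $U(\mathfrak g)$ is a Weyl field only if $\mathfrak g\cong\mathfrak{sl}_n$. The new cases are $\mathfrak{sp}_{2n}$ ($n\ge2$) and $G_2$, and they complete the solution of the 1966 Gelfand–Kirillov conjecture for simple Lie algebras. We also determine exactly which extensions of the centre inside $k(\mathfrak h)$ turn this skew field into a Weyl field. The main tools are specialization and cancellation theorems for birational cotangent structures.

## 1. Introduction

All fields have characteristic zero, and $k$ is algebraically closed. Write $A_n(E)$ for the $n$-th Weyl algebra over a field $E$. A *Weyl field* is a skew field isomorphic to some $\operatorname{Frac}A_n(E)$. Gelfand and Kirillov [GK66] conjectured that for every algebraic Lie algebra $\mathfrak g$ over $k$, the skew field $D(\mathfrak g)=\operatorname{Frac}U(\mathfrak g)$ is a Weyl field with $E$ purely transcendental over $k$. The first counterexamples [AOV] were not semisimple.

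From now on $\mathfrak g$ is reductive, with Cartan subalgebra $\mathfrak h$ and Weyl group $W$. We identify $\mathfrak g=\mathfrak g^*$, $\mathfrak h=\mathfrak h^*$ and $Z(U(\mathfrak g))=k[\mathfrak h]^W$.

### Previous results

* The conjecture holds for $\mathfrak{sl}_n$ and $\mathfrak{gl}_n$ [GK66].
* For every $\mathfrak g$, the skew field $D(\mathfrak g)$ becomes a Weyl field when its centre $k(\mathfrak h)^W$ is extended to $k(\mathfrak h)$ [GK69].
* Premet [Pr10] disproved the conjecture in types $B_n$ ($n\geq3$), $D_n$ ($n\ge4$), $E_6,E_7,E_8$ and $F_4$. He used reduction modulo $p$ and the irrationality of $k(\mathfrak g)$ over its field of invariants [CKPR].

In types $C_n$ and $G_2$ that field extension is rational [CKPR, AFR], so Premet's obstruction vanishes. These cases remained open, even for $\mathfrak{sp}_4$; see [Li, §4.3] for a recent account. Premet considered it plausible that the conjecture holds in type $C$.

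### New results

**Theorem A.** *The skew field $D(\mathfrak g)$ is a Weyl field if and only if every simple factor of $\mathfrak g$ has type $A$. In particular, the Gelfand–Kirillov conjecture is false for $\mathfrak{sp}_{2n}$ ($n\ge2$) and for $G_2$.*

*More precisely, suppose that some simple factor is not of type $A$. Then:*

1. *For no $m,r\ge0$ is $\operatorname{Frac}\big(U(\mathfrak g)\otimes A_m(k)[z_1,\dots,z_r]\big)$ isomorphic to the skew field of twisted differential operators on a smooth irreducible variety over a field.*
2. *The Poisson field $k(\mathfrak g^*)$ is not generated over its Poisson centre by Darboux coordinates.*

The second theorem says how far the centre has to be extended. For a subgroup $H\subseteq W$ put
$$U_H=U(\mathfrak g)\otimes_{k[\mathfrak h]^W}k[\mathfrak h]^H,\qquad D_H=\operatorname{Frac}U_H,\qquad E_H=k(\mathfrak h)^H .$$
Thus $D_W=D(\mathfrak g)$, and $H=1$ is the case treated in [GK69].

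**Theorem B.** *The skew field $D_H$ is a Weyl field if and only if $H$ is contained in a parabolic subgroup of $W$ all of whose irreducible components have type $A$.*

Our starting point was the programme of Futorny, Grantcharov, Ramirez and Zadunaisky [FGRZ] to develop Gelfand–Tsetlin theory for $\mathfrak{sp}_{2n}$. In type $A$, the Gelfand–Tsetlin formulas realize $U(\mathfrak{gl}_n)$ as a Galois ring [FO] in an algebra of invariant difference operators
$$\mathcal K=(k(V)\rtimes M)^\Gamma .$$
Here $V$ is a finite-dimensional vector space, $M$ is a group of translations generated by linearly independent vectors, and $\Gamma$ is a finite group of affine transformations of $V$ normalizing $M$. A Galois ring in $\mathcal K$ has the same skew field as $\mathcal K$.

**Corollary C.** *If $\mathfrak g$ has a simple factor not of type $A$, then $U(\mathfrak g)$ is not a Galois ring in any such $\mathcal K$.*

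### Method

We weaken "Weyl field" to a property, called *polarized*, which means "birationally a twisted cotangent bundle". This property survives symplectic degenerations (§2) and cancellation of a symplectic plane (§3). It therefore passes from $D(\mathfrak g)$ to the transversal slice at any point of $\mathfrak g$ defined over any extension of $k$ (§4). Outside type $A$, one such slice gives an anisotropic quadric surface that is not ruled (§5).

The specialization theorem is a symplectic counterpart of Matsusaka's theorem on the specialization of ruledness [Ma].

**Remark.** The introduction of [Pr10] credits Nghiem with proving the conjecture for $\mathfrak{sp}_{2n}\ltimes k^{2n}$ and $\mathfrak{so}_n\ltimes k^n$. I have not consulted Nghiem's paper. Up to a quadratic extension of the centre in the orthogonal case, these skew fields have the form in Theorem A(1), with $\mathfrak g=\mathfrak{sp}_{2n-2}$ and $\mathfrak{so}_{n-1}$. So for large $n$ that statement can hold only in the weak form that allows an extension of the centre.

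## 2. Polarizations and their specialization

The following definition treats skew fields and Poisson fields together.

**Definition 2.1.** A *bracket field* over a field $E$ is a skew field $D$ containing $E$ in its centre, with an $E$-bilinear Lie bracket such that
$$\{a,bc\}=\{a,b\}c+b\{a,c\},\qquad ab-ba=\varepsilon\{a,b\}$$
for a fixed $\varepsilon\in E$.

For $\varepsilon=0$ this is a Poisson field. Unless stated otherwise, a noncommutative skew field carries its commutator.

**Definition 2.2.** A *polarization* of $D$ over $E$ is a commutative subfield $L\supseteq E$, finitely generated over $E$, with $\{L,L\}=0$ and the following property. For some transcendence basis $q_1,\dots,q_n$ of $L/E$ there are *momenta* $p_1,\dots,p_n\in D$ such that
$$\{p_i,\ell\}=\partial\ell/\partial q_i\quad(\ell\in L),\qquad \{p_i,p_j\}\in L,$$
and $L,p_1,\dots,p_n$ generate $D$ as a skew field. If such an $L$ exists, $D$ is *polarized over $E$*.

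Weyl fields, skew fields of twisted differential operators, and Poisson fields generated by Darboux coordinates are all polarized. We record some elementary properties.

**(P1)** Momenta may be changed by adding elements of $L$. Every $E$-derivation of $L$ has the form $\{p,\cdot\}$ with $p\in P:=L+\sum Lp_i$. The space $P$ is closed under the bracket, and the elements of $P$ acting trivially on $L$ are those of $L$. Hence every transcendence basis $q'$ of $L/E$ has momenta, namely $p'_i=\sum_j(\partial q_j/\partial q'_i)p_j$.

**(P2)** The subring $L[p]$ generated by $L$ and the momenta is the left $L$-span of the ordered monomials $p^\alpha$. Filtering by degree in $p$ shows that it is Noetherian. So it is an Ore domain with skew field $D$.

Moreover, $\operatorname{GKdim}_EL[p]\le2n$. Indeed, any finite subset lies in some $O[p]$, where $O\subset L$ is a finitely generated $E$-algebra, stable under the $\partial/\partial q_i$ and containing the $\{p_i,p_j\}$. Give the generators of $O$ degree one and the $p_i$ a sufficiently large degree. Then $O[p]$ grows no faster than a polynomial ring in $n$ variables over $O$.

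**(P3)** If $E'/E$ is a field extension and $D\otimes_EE'$ is an Ore domain, its skew field is polarized over $E'$ by $\operatorname{Frac}(L\otimes_EE')$.

**(P4)** Suppose the bracket is the commutator. Commuting with the $q_j$ lowers the degree in $p$. Thus $L[p]$ is simple, and its centre is the algebraic closure of $E$ in $L$. A simple Ore domain has the same centre as its skew field. So $D$ is polarized over its centre.

A Poisson field $K$ is *symplectic over $E$* if it is finitely generated over $E$ and the bracket induces a nondegenerate form on $\Omega_{K/E}$. Let $2N$ be its transcendence degree. Linear algebra in $\Omega_{K/E}$ gives:

**(P5)** If $q_1,\dots,q_n\in K$ are algebraically independent over $E$ and Poisson commute, then $n\le N$. If $n=N$, their Poisson centralizer is the algebraic closure of $E(q_1,\dots,q_N)$ in $K$.

**Theorem 2.3 (specialization).** *Let $D$ be a bracket field over $E$, and let $v:D^\times\to\mathbb Z$ be a valuation with valuation ring $R$. Assume that:*

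* *$v(t)=1$ for some $t\in E$, and $\{R,R\}\subseteq R$;*
* *$\kappa=R/tR$ is commutative of characteristic zero;*
* *with the induced bracket, $\kappa$ is symplectic over the residue field $\bar E$ of $E$.*

*Let $L$ be a polarization of $D$ over $E$, with residue field $\bar L$. Then the algebraic closure $\Lambda$ of $\bar L$ in $\kappa$ is a polarization of $\kappa$ over $\bar E$.*

*Proof.* Put $n=\operatorname{trdeg}_EL$ and $2N=\operatorname{trdeg}_{\bar E}\kappa$. Scaling by powers of $t$ gives
$$v(\{a,b\})\ge v(a)+v(b).\tag{1}$$

*Step 1: $\operatorname{trdeg}_{\bar E}\bar L=n$.* Let $q_1,\dots,q_d\in L\cap R$ lift a transcendence basis of $\bar L/\bar E$. They are algebraically independent over $E$, so $d\le n$.

Suppose $d<n$. Then some nonzero $E$-derivation $\partial$ of $L$ kills $q_1,\dots,q_d$. By (P1) and (1), $v(\partial a)$ is bounded below for $a\in L\cap R$. Multiply $\partial$ by a power of $t$ so that the minimum is $0$. It then induces a nonzero $\bar E$-derivation of $\bar L$ killing a transcendence basis. This is impossible in characteristic zero.

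Thus $q_1,\dots,q_n$ is a transcendence basis of $L/E$. Choose momenta $p_i$ for it.

*Step 2: $n=N$.* By (P5), $n\le N$. By (P2), the residues of the elements of $L[p]\cap R$ generate the field $\kappa$. Choose $2N$ such elements whose residues are algebraically independent over $\bar E$. Their ordered monomials are linearly independent over $E$. Hence $2N\le\operatorname{GKdim}_EL[p]\le2n$.

By (P5), $\Lambda$ is therefore the Poisson centralizer of $\bar q_1,\dots,\bar q_n$ in $\kappa$.

*Step 3: lifting $\Lambda$.* Let $\hat D\supset\hat R$ be the completions. The bracket extends to them by (1). Since $\kappa/\bar E$ is finitely generated, $\Lambda=\bar L(\bar a)$ for some $\bar a$. Lift the minimal polynomial of $\bar a$ to a monic $f=\sum f_jX^j\in(L\cap R)[X]$. We evaluate $f$ on $\hat R$ with the coefficients on the left.

Because $\kappa$ is commutative and $t$ is central,
$$f(x+y)\equiv f(x)+f'(x)y\pmod{t^{m+1}\hat R}\qquad(x\in\hat R,\ y\in t^m\hat R,\ m\ge1).$$
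Here $f'(x)$ is a unit when $x$ has residue $\bar a$. Newton's iteration therefore gives a unique root $a\in\hat R$ of $f$ with residue $\bar a$.

For $\ell\in L^\times$, the element $\ell a\ell^{-1}$ is a root with the same residue, so it equals $a$. Hence $L_1=L[a]$ is a commutative field, finite over $L$, with residue field $\Lambda$.

Any derivation $\delta:L_1\to\hat D$ vanishing on $L$ is zero. Indeed,
$$0=\delta f(a)=\sum_jf_j\sum_{i<j}a^i\,\delta(a)\,a^{j-1-i},$$
and if $\delta(a)\neq0$, the right side equals $f'(a)\delta(a)$ plus terms of higher valuation.

Apply this first to $\{\ell,\cdot\}$ for $\ell\in L$, then to $\{\ell,\cdot\}$ for $\ell\in L_1$, and finally to $\{p_i,\cdot\}-\partial/\partial q_i$. We obtain
$$\{L_1,L_1\}=0,\qquad \{p_i,\ell\}=\partial\ell/\partial q_i\quad(\ell\in L_1).$$

*Step 4: making the momenta integral.* Suppose $v(p_i)=-m<0$. Since $\{t^mp_i,q_j\}=t^m\delta_{ij}$, the residue of $t^mp_i$ Poisson commutes with all $\bar q_j$. It therefore lies in $\Lambda$, and subtracting an element of $L_1$ from $p_i$ increases its valuation.

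After finitely many such steps we obtain $p_i'\in(p_i+L_1)\cap\hat R$. These elements still act on $L_1$ as $\partial/\partial q_i$, and $\{p_i',p_j'\}\in L_1\cap\hat R$. Their residues $\pi_i$ thus satisfy
$$\{\pi_i,\lambda\}=\partial\lambda/\partial\bar q_i\quad(\lambda\in\Lambda),\qquad\{\pi_i,\pi_j\}\in\Lambda .$$
The derivation $\{\cdot,\bar q_j\}$ kills $\Lambda$ and sends $\pi_i$ to $\delta_{ij}$. So the $\pi_i$ are algebraically independent over $\Lambda$.

*Step 5: generation.* Every nonzero $b\in L[p]$ can be written as $\sum\ell_\alpha p'^\alpha$ with $\ell_\alpha\in L_1$. Let $m=\min v(\ell_\alpha)$. By Step 4, $t^{-m}b$ has a nonzero residue in $\Lambda[\pi_1,\dots,\pi_n]$. Every element of $D$ is a fraction of elements of $L[p]$. Hence $\kappa=\Lambda(\pi_1,\dots,\pi_n)$. ∎

We will mostly use a graded form of this theorem. Recall that a valuation $\nu$ on an Ore domain extends uniquely to its skew field. By the Leibniz rule, an inequality
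$$\nu(\{a,b\})\ge\nu(a)+\nu(b)-d\tag{2}$$
persists under this extension.

**Corollary 2.4.** *Let $D$ be a bracket field over $E$. Let $\nu:D^\times\to\mathbb Z$ be a valuation, trivial on $\mathbb Q$, such that $\operatorname{gr}D$ is commutative and (2) holds for a fixed $d\in\mathbb Z$. Give $D^\circ=\operatorname{Frac}\operatorname{gr}D$ the induced bracket of degree $-d$, and suppose that it is symplectic over $E^\circ=\operatorname{Frac}\operatorname{gr}E$.*

*If $L$ is a polarization of $D$ over $E$, then the algebraic closure of $\operatorname{Frac}\operatorname{gr}L$ in $D^\circ$ is a polarization of $D^\circ$ over $E^\circ$.*

*Proof.* Adjoin a central variable $t$, and give $D(t)$ the bracket $t^d\{\,,\}$. It is polarized over $E(t)$ by $L(t)$. Define a valuation by $v(\sum a_it^i)=\min_i(\nu(a_i)+i)$.

Sending the initial form of $a\in D$ to the residue of $t^{-\nu(a)}a$ identifies $D^\circ$ with the residue field of $D(t)$, compatibly with the brackets. The residue fields of $E(t)$ and $L(t)$ are $E^\circ$ and $\operatorname{Frac}\operatorname{gr}L$. Apply Theorem 2.3. ∎

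## 3. Cancellation

**Theorem 3.1.** *Let $K$ be a Poisson field that is symplectic over $E$.*

1. *If $K(w)$ is polarized over $E(w)$, where $w$ is a Poisson central variable, then $K$ is polarized over $E$.*
2. *Let $K'=K(x,y)$, where $\{y,x\}=1$ and the variables $x,y$ Poisson commute with $K$. If $K'$ is polarized over $E$, then so is $K$.*

*Proof.* Part 1 is Theorem 2.3 for the $w$-adic valuation.

For part 2, let $\operatorname{trdeg}_EK=2n$ and put $w=xy$. Then $K'=K(w)(x)\subset K(w)((x))$. Say that the elements of $K(w)x^j$ have degree $j$. The bracket is homogeneous of degree $0$. The derivation $\theta=\{w,\cdot\}$ acts in degree $j$ as multiplication by $j$, so $\ker\theta=K(w)$.

Apply Corollary 2.4 to the $x$-adic valuation. The associated graded ring is $K(w)[x^{\pm1}]$, whose Poisson field is again $K'$. We obtain a polarization $L$ of $K'$ that is algebraically closed in $K'$ and has a homogeneous transcendence basis $q_0,\dots,q_n$. After an invertible monomial change, $q_1,\dots,q_n$ have degree $0$. By (P5), $L$ is the Poisson centralizer of the $q_i$. Choose momenta $p_0,\dots,p_n$.

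Suppose $q_i$ has degree $0$. The constant term $p_i^0\in K(w)$ of the Laurent series $p_i$ then satisfies $\{p_i^0,q_j\}=\delta_{ij}$ for all $j$. Hence $p_i-p_i^0\in L$, and we may replace $p_i$ by $p_i^0$.

If $q_0$ also had degree $0$, then $\theta$ would kill $L$ and all the momenta, hence all of $K'$. This is false, so $m=\deg q_0\ne0$. Since $\{w/(mq_0),q_j\}=\delta_{0j}$, we may take $p_0=w/(mq_0)$. Therefore
$$K'=L(w,p_1,\dots,p_n).$$
The displayed generators are algebraically independent over $L$ and are killed by $\theta$. On $L$, the derivation $\theta$ acts as $mq_0\,\partial/\partial q_0$.

Write an element of $\ker\theta$ in lowest terms as $f/g$, with $f,g\in L[w,p_1,\dots,p_n]$ and some coefficient of $g$ equal to $1$. From $\theta(f)g=f\theta(g)$ we get $g\mid\theta(g)$, so $\theta(g)\in Lg$. The normalized coefficient forces $\theta(g)=0$, and then $\theta(f)=0$. Thus
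$$K(w)=L^\theta(w,p_1,\dots,p_n),\qquad\text{where }L^\theta=L\cap\ker\theta .$$

The field $L^\theta$ is finite over $E(q_1,\dots,q_n)$. For $i,j\geq 1$ it is stable under $\{p_i,\cdot\}$ and contains $\{p_i,p_j\}$. So $L^\theta(w)$ is a polarization of $K(w)$ over $E(w)$. Apply part 1. ∎

## 4. From the enveloping algebra to transversal slices

### The classical limit

Let $X_H=\mathfrak g\times_{\mathfrak h/W}\mathfrak h/H$. It is flat over $\mathfrak h/H$, and its geometric generic fibre is a regular semisimple orbit. So $X_H$ is integral, and $K_H=k(X_H)$ is symplectic over $E_H$.

The graded $k[\mathfrak h]^W$-module $k[\mathfrak h]^H$ is free. The PBW filtration and the degree filtration therefore give $\operatorname{gr}U_H=k[X_H]$. In particular, $U_H$ is a Noetherian domain.

**Proposition 4.1.** *If $\operatorname{Frac}\big(U_H\otimes A_m(k)[z_1,\dots,z_r]\big)$ is polarized over its centre, then $K_H$ is polarized over $E_H$.*

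*Proof.* The centre of $D(\mathfrak g)$ is $E_W$. Hence $D(\mathfrak g)\otimes_{E_W}A_m(E_H(z))$ is simple with centre $E_H(z)$. This is therefore also the centre of the skew field in the statement.

Filter $U_H$ as above, filter $A_m(k)$ by order, and put the $z_i$ in degree $0$. Apply Corollary 2.4 with $\nu=-\deg$ and $d=-1$. It shows that $K_H(z)(x_1,y_1,\dots,x_m,y_m)$ is polarized over $E_H(z)$. Remove the extra variables with Theorem 3.1. ∎

### Slices

We need the formal version of Weinstein's splitting theorem [We]. We include the proof because our ground field will not be algebraically closed.

**Lemma 4.2.** *Let $A$ be a formal power series ring over a field, with a continuous Poisson bracket. Let $I=(v_1,\dots,v_{2r})$ be a proper ideal such that the matrix $(\{v_i,v_j\})$ has an inverse $(c^{ij})$.*

*Then $I$ has generators $x_1,y_1,\dots,x_r,y_r$ satisfying the Darboux relations, and $A=C[[x,y]]$, where $C$ is their Poisson centralizer. The bracket on $C\cong A/I$ is the Dirac bracket*
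$$\{a,b\}-\sum_{i,j}\{a,v_i\}c^{ij}\{v_j,b\}\pmod I .$$

*Proof.* Reorder the $v_i$ so that $\{v_2,v_1\}$ is a unit. Put $x=v_1$ and $\delta=\{\cdot,x\}$. We solve $\delta y=1$ with $y\in v_2A^\times$ by successive approximation. Start with $y=v_2/\delta(v_2)$. Whenever $\delta y=1+av_2^j$, subtract $av_2^{j+1}/((j+1)\delta(v_2))$ from $y$.

Taylor's formula for the commuting derivations $\{\cdot,x\}$ and $\{y,\cdot\}$ gives $A=C_1[[x,y]]$, where $C_1$ is the centralizer of $x$ and $y$. The constant terms of $v_3,\dots,v_{2r}$ satisfy the hypothesis in $C_1$, so induction applies.

Finally, the Dirac bracket vanishes when one argument lies in $I$, and on $C$ it agrees with $\{\,,\}$ modulo $I$. ∎

Let $k'/k$ be a field extension, let $s\in\mathfrak g_{k'}$ be semisimple, and let $\mathfrak l$ be its centralizer. Put $\mathfrak c=\operatorname{Spec}k'[\mathfrak l]^{\mathfrak l}$. Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple in $\mathfrak l$, possibly zero, and let $S=e+\mathfrak l_f$ be its Slodowy slice.

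We use the following standard facts ([Pr02, §5], [GG, §3]; see also [LNS, §3]).

* With the Dirac bracket and the Kazhdan grading, $k'[S]$ is a positively graded Poisson algebra whose bracket has degree $-2$.
* Invariants of $\mathfrak l$ of degree $j$ restrict to Poisson central elements of degree $2j$.
* The map $S\to\mathfrak c$ is flat. Its generic fibre is geometrically integral and symplectic.

Theorem A needs only the case $e=0$, where $S=\mathfrak l$ and linear functions have degree $2$.

**Proposition 4.3.** *Consider either of the following situations:*

* *(a) $H=W$ and $B=\mathfrak c$;*
* *(b) $s\in\mathfrak h^H$ and $B=(\mathfrak h/H)_{k'}$.*

*Let $Y$ be the generic fibre of $S\times_{\mathfrak c}B\to B$. If $K_H$ is polarized over $E_H$, then the function field of $Y$ is polarized over $k'(B)$.*

*Proof.* By (P3), $k'(X_H)$ is polarized over $k'(\mathfrak h)^H$.

Put $\xi=s+e$. The ideal of $s+S$ in $\mathfrak g_{k'}$ is generated by the functions $u-u(\xi)$ with $u\in\mathfrak l^\perp\oplus[f,\mathfrak l]$. This space is complementary to $\mathfrak l_e$, which is the radical of the form $(\xi,[\cdot,\cdot])$. So Lemma 4.2 applies, and gives $\hat{\mathcal O}_{\mathfrak g,\xi}=C[[x,y]]$.

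We have $[\mathfrak l,\mathfrak l^\perp]\subseteq\mathfrak l^\perp$, so the generators from $\mathfrak l^\perp$ do not contribute to the Dirac bracket of two functions on $\mathfrak l$. Translation by $s$ is a Poisson automorphism of $\mathfrak l$. Hence $C$ is the completion of the Poisson algebra $k'[S]$.

The invariants of $\mathfrak g$ are Poisson central. They therefore lie in $C$, where they coincide with their restrictions to $s+S$.

The map $\mathfrak c\to(\mathfrak h/W)_{k'}$ induced by $u\mapsto s+u$ is étale at $0$. Indeed, over an algebraic closure it is the map $\mathfrak h/W_s\to\mathfrak h/W$ near $s$, where $W_s$ is the stabilizer of $s$. In case (b), translation by $s$ is also an automorphism of $\mathfrak h/H$. In both cases, the completion of $(\mathfrak h/H)_{k'}$ at the image of $s$ is thus identified with the completion of $B$ at $0$.

Consider the point of $X_H$ determined by $\xi$ and the image of $s$. By the above, its completed local ring is the completion of the Poisson domain
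$$\mathcal A=k'[S\times_{\mathfrak c}B][x_1,y_1,\dots,x_r,y_r],$$
and the closure of $k'[\mathfrak h]^H$ in it is the completion of $k'[B]$.

Grade $\mathcal A$ using the Kazhdan grading on $k'[S]$, twice the usual grading on $k'[B]$, and $\deg x_i=\deg y_i=1$. The bracket has degree $-2$. The degree of the lowest term then defines a valuation $\nu$ on $k'[X_H]$ satisfying (2) with $d=2$. By density,
$$\operatorname{gr}k'[X_H]=\mathcal A,\qquad\operatorname{gr}k'[\mathfrak h]^H=k'[B].$$
Corollary 2.4 shows that $\operatorname{Frac}\mathcal A$ is polarized over $k'(B)$. Theorem 3.1 removes the $x_i$ and $y_i$. ∎

If $Y$ is a surface, the conclusion implies that $Y$ is *ruled*. By this we mean that $Y$ is birational, over its ground field, to $C\times\mathbb P^1$ for some curve $C$.

## 5. Proof of Theorem A

**Lemma 5.1.** *Suppose $\mathfrak g$ has a simple factor not of type $A$. Let $k'=k(a,b)$ be a rational function field. Then there is a semisimple $s\in\mathfrak g_{k'}$ whose centralizer is the direct sum of an abelian algebra and a three-dimensional simple algebra with anisotropic Killing form.*

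*Proof.* The Dynkin diagram of $\mathfrak g$ contains $B_2$, $D_4$ or $G_2$. Let $\mathfrak m$ be the corresponding Levi subalgebra. It suffices to solve the problem in $[\mathfrak m,\mathfrak m]$. Adding a general central element of $\mathfrak m$ to the solution then forces its centralizer into $\mathfrak m$.

*Type $B_2=C_2$.* The form $q=\langle1,a,b\rangle$ is anisotropic, while $q\perp\langle-a,-b\rangle$ is split. So the split algebra $\mathfrak{so}_5$ contains $\mathfrak{so}(q)\oplus\mathfrak{so}\langle-a,-b\rangle$. This subalgebra is the centralizer of any nonzero $s$ in its second summand.

*Types $D_4$ and $G_2$.* Let $Q$ be the quaternion division algebra $(a,b)$. Let $n_Q$ be its norm form and $Q^0$ its Lie algebra of pure quaternions, whose Killing form is anisotropic.

The form $n_Q\perp-n_Q$ is hyperbolic. So the split algebra $\mathfrak{so}_8$ contains $\mathfrak{so}(n_Q)\oplus\mathfrak{so}(-n_Q)\cong(Q^0)^4$.

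The Cayley–Dickson double of $Q$ with norm $n_Q\perp-n_Q$ is the split octonion algebra. Its derivations preserving $Q$ form a subalgebra $(Q^0)^2$ of the split algebra $G_2$ [SV, §2.1].

In both cases we have a subalgebra $(Q^0)^j$ of full rank. Choose a line in each summand. The sum of these lines is a Cartan subalgebra, and the sum of the last $j-1$ lines is the kernel of a root. The centralizer of a general $s$ in this kernel is the direct sum of the kernel and the first copy of $Q^0$. ∎

**Lemma 5.2.** *Let $q$ be an anisotropic ternary quadratic form over a field $F$. Let $E=F(\lambda)$, with $\lambda$ transcendental. Then the surface $q(u)=\lambda$ is not ruled over $E$.*

*Proof.* Let $X\subset\mathbb P^3_E$ be the smooth quadric defined by $q\perp\langle-\lambda\rangle$. The values of $q$ on nonzero vectors of $E^3$ are nonzero and have even $\lambda$-adic valuation. Hence $X(E)=\emptyset$.

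The discriminant of $X$ has odd valuation, so the Galois group interchanges the two rulings. Thus $\operatorname{Pic}(X_{\bar E})^{\mathrm{Gal}}$ is generated by the hyperplane class. The exact sequence
$$\operatorname{Pic}X\to\operatorname{Pic}(X_{\bar E})^{\mathrm{Gal}}\to\operatorname{Br}E\to\operatorname{Br}E(X)$$
then shows that $\operatorname{Br}E\to\operatorname{Br}E(X)$ is injective.

Suppose $X$ is birational to $C\times\mathbb P^1$, with $C$ smooth and projective. Since $X$ is geometrically rational, $C$ is a conic. Its Brauer class dies in $E(C)\subset E(X)$, so that class is trivial and $C\cong\mathbb P^1$. Then $X$ is rational over the infinite field $E$. This contradicts $X(E)=\emptyset$. ∎

*Proof of Theorem A.* If all simple factors have type $A$, then $D(\mathfrak g)$ is a Weyl field by [GK66], applied to each factor.

Otherwise take $s$ as in Lemma 5.1, and take $e=0$. The invariants of $\mathfrak l$ are generated by linear coordinates on its centre and by the Killing form of $[\mathfrak l,\mathfrak l]$. So the generic fibre of $\mathfrak l\to\mathfrak c$ is a surface as in Lemma 5.2, with $F$ purely transcendental over $k'$. This surface is not ruled.

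By Proposition 4.3(a), $K_W=k(\mathfrak g^*)$ is not polarized over its Poisson centre $E_W$. This proves (2). Proposition 4.1 and (P4) give (1), which includes the assertion that $D(\mathfrak g)$ is not a Weyl field. ∎

## 6. Proof of Theorem B

### 6.1. Sufficiency

Let $\mathfrak p=\mathfrak l\oplus\mathfrak n$ be a parabolic subalgebra such that $H\subseteq W_{\mathfrak l}$ and all simple factors of $\mathfrak l$ have type $A$. By extension of scalars, it suffices to treat $H=W_{\mathfrak l}$.

Let $G$ be a connected reductive group with Lie algebra $\mathfrak g$, and let $N=\exp\mathfrak n$. The action of $\mathfrak g$ on $G/N$ commutes with the right action of the Levi subgroup. Restricting to the big cell gives the usual homomorphism
$$U(\mathfrak g)\to A_r(k)\otimes U(\mathfrak l),\qquad r=\dim\mathfrak n.$$
On centres it is the Harish-Chandra map. It therefore extends to a homomorphism $\varphi_{\mathfrak p}:U_H\to A_r(k)\otimes U(\mathfrak l)$.

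For a Borel subalgebra $\mathfrak b$, the map $\varphi_{\mathfrak b}$ is injective and induces an isomorphism of skew fields [GK69]. This also follows from localization [BB] at the generic central character. For a twisted differential operator $d$ on the big cell, the sheaf of left ideals $\{a: ad\text{ is regular}\}$ has a nonzero global section $a$, and $d=a^{-1}(ad)$.

Take $\mathfrak b\subseteq\mathfrak p$. After extending scalars from $k[\mathfrak h]^H$ to $k[\mathfrak h]$, we have
$$\varphi_{\mathfrak b}=(1\otimes\varphi_{\mathfrak b\cap\mathfrak l})\circ\varphi_{\mathfrak p}.$$
So $\varphi_{\mathfrak p}$ induces an isomorphism of skew fields after the finite extension $k(\mathfrak h)/E_H$, and hence also before it. Thus $D_H\cong\operatorname{Frac}(A_r(k)\otimes U(\mathfrak l))$, which is a Weyl field by [GK66].

### 6.2. Known facts used for necessity

Let $\mathfrak g_1$ be simple and not of type $A$, with Cartan subalgebra $\mathfrak h_1$ and Weyl group $W_1$. Let $S_1$ be the slice of a subregular triple.

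**(F1)** (Brieskorn, Slodowy [Sl1, §§6.2, 7.5, 8.7].) The family $S_1\to\mathfrak h_1/W_1$ is the family of surfaces in the table below. Here $\langle\cdots\rangle$ denotes a linear combination whose coefficients are coordinates on the base. The automorphism $\gamma$ is induced by an element of the adjoint group, of the same order, that centralizes the triple. We write $\omega$ for a primitive cube root of unity.

| Type | Equation | $\gamma(x,y,z)$ |
|---|---|---|
| $B_n$, $n\ge2$ | $xy=z^{2n}+\langle1,z^2,\dots,z^{2n-2}\rangle$ | $(y,x,-z)$ |
| $C_n$, $n\ge3$ | $x^2+zy^2=z^n+\langle1,z,\dots,z^{n-1}\rangle$ | $(-x,-y,z)$ |
| $D_n$, $n\ge4$ | $x^2+zy^2=z^{n-1}+\langle y,1,z,\dots,z^{n-2}\rangle$ | identity |
| $G_2$ | $z^2=x^3+y^3+\langle1,xy\rangle$ | $(\omega x,\omega^{-1}y,z)$ |
| $F_4$ | $z^2=x^3+y^4+\langle1,y^2,x,xy^2\rangle$ | $(x,-y,-z)$ |
| $E_6$ | $z^2=x^3+y^4+\langle y^i,xy^i:0\le i\le2\rangle$ | identity |
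| $E_7$ | $z^2=x^3+xy^3+\langle1,y,y^2,y^3,y^4,x,xy\rangle$ | identity |
| $E_8$ | $z^2=x^3+y^5+\langle y^i,xy^i:0\le i\le3\rangle$ | identity |

**(F2)** ([Sl1, §§5.3, 6.3, 7.5], [Sl2, §4].) Let $\bar Y$ be the geometric generic fibre. The absolute Galois group of $k(\mathfrak h_1)^{W_1}$ acts on $\operatorname{Pic}(\bar Y)^\gamma_{\mathbb Q}$ through the reflection representation of $W_1$.

This is the Picard group form of the monodromy theorem. The simultaneous resolution identifies $H^2(\bar Y,\mathbb Q)\supseteq\operatorname{Pic}(\bar Y)_{\mathbb Q}$ with $H^2$ of the Dynkin curve. The $\gamma$-orbits of components of that curve are indexed by the simple roots $\alpha$. The homogeneous line bundle of weight $\mu$ has degree $\langle\mu,\alpha^\vee\rangle$ on the components of type $\alpha$. So the rational weight space maps isomorphically onto the $\gamma$-invariants.

**(F3)** (Segre, Manin, Iskovskikh; see [Is79], [Is96, §4].) The following surfaces are not rational over their ground field:

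* del Pezzo surfaces of degree at most $3$ and Picard rank one;
* relatively minimal conic bundles over $\mathbb P^1$ with at least four degenerate geometric fibres.

### 6.3. A twisted slice

Assume that $H$ lies in no parabolic subgroup with all components of type $A$. Take a general $s\in\mathfrak h^H$. Its centralizer $\mathfrak l$ has centre $\mathfrak h^H$, and $H\subseteq W_{\mathfrak l}$. So $\mathfrak l$ has a simple factor $\mathfrak g_1$ not of type $A$, and $\mathfrak h_1^H=0$.

Let $m$ be the order of $\gamma$, and let $\zeta$ be a primitive $m$-th root of unity. Since $\gamma$ lies in a torus, $\gamma=\chi(\zeta)$ for some cocharacter $\chi$ of the adjoint group. Let $\tau$ be a variable, and put $c=\tau^m$ and $k'=k(c)$.

Conjugate the subregular triple by $\chi(\tau)$. The result is fixed by $\tau\mapsto\zeta\tau$, because $\chi(\zeta\tau)=\chi(\tau)\gamma$. It is therefore a triple in the *split* algebra $(\mathfrak g_1)_{k'}$. Its slice is the twist of $S_1$ by $\gamma$ along $k(\tau)/k'$.

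Add regular triples in the other simple factors of $\mathfrak l$. Their slices map isomorphically onto the corresponding adjoint quotients. The variety $Y$ of Proposition 4.3(b) is then a surface over $E=E_H(c)$. It is obtained from the generic surface in the table by extending scalars to $E$ and twisting by $\gamma$ along $E(\tau)/E$.

The absolute Galois group of $E$ acts on $\operatorname{Pic}(Y_{\bar E})$ through its quotient $\operatorname{Gal}(\bar E_H/E_H)\times\langle\gamma\rangle$. By (F2) and $\mathfrak h_1^H=0$, we have $\operatorname{Pic}(Y_{\bar E})^{\mathrm{Gal}}_{\mathbb Q}=0$. Consequently:

**(∗)** *For every smooth compactification $X$ of $Y$, the space $\operatorname{Pic}(X_{\bar E})^{\mathrm{Gal}}_{\mathbb Q}$ is spanned by the Galois orbit sums of the boundary components.*

### 6.4. The surface $Y$ is not ruled

We first show that $Y$ is birational to a surface listed in (F3). The closures below are $\gamma$-equivariant, so they can be twisted along with $Y$.

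*Types $B_n,C_n,D_n$.* The fibres of the coordinate $z$ are affine conics. Close them in $\mathbb P^2$ and twist. Extend the result to a smooth projective surface $X\to\mathbb P^1$.

Over $\mathbb A^1$ the discriminant is squarefree, of degree $2n$, $n+1$ or $n$ respectively. So there are at least four degenerate geometric fibres there, each a pair of lines. The boundary consists of the fibre at infinity and a bisection $\Delta$. The components of $\Delta$ form a single Galois orbit: in type $B$ the two components are interchanged by $\gamma$, and in types $C$ and $D$ the bisection is geometrically irreducible.

Suppose some Galois orbit of components of degenerate fibres over $\mathbb A^1$ consists of disjoint curves. Its sum $Z$ has $Z^2<0$. By (∗), $Z$ is equivalent to $a\Delta+Z_\infty$, with $a\in\mathbb Q$ and $Z_\infty$ supported in the fibre at infinity. Intersecting with a fibre gives $a=0$. Hence $Z^2=Z\cdot Z_\infty=0$, a contradiction.

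So none of these degenerate fibres can be removed by a contraction. A relatively minimal model of $X$ therefore has at least four degenerate geometric fibres.

*Exceptional types.* Homogenize the equation using a variable $w$ of weight one. The closure $X$ is as follows.

| Type | Weights of $x,y,z$ | $K_X^2$ | Boundary $w=0$ |
|---|---|---|---|
| $G_2$ | $1,1,1$ | $3$ | $x^3+y^3=0$ |
| $F_4$, $E_6$ | $1,1,2$ | $2$ | $z^2=y^4$ |
| $E_7$ | $1,1,2$ | $2$ | $z^2=y^3(x+ay)$ |
| $E_8$ | $2,1,3$ | $1$ | $z^2=x^3$ |

Each boundary curve has a single singular point. At that point the $w$-derivative of the equation is, up to sign, $z^2$, $x^3$, $x^3$ or $y^5$ respectively, and it is nonzero. So $X$ is a smooth del Pezzo surface.

In types $E_7$ and $E_8$ the boundary is geometrically irreducible. In types $G_2$ and $F_4$ its components are permuted transitively by $\gamma$. In these four cases (∗) shows that $X$ has Picard rank one.

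In type $E_6$ the boundary consists of two $(-1)$-curves defined over $E$. Contracting one of them gives a cubic surface, which has Picard rank one by (∗).

*Conclusion.* Suppose $Y$ is birational to $C\times\mathbb P^1$. Since $Y$ is geometrically rational, we may take $C$ to be a conic. Then $Y$ is rational over $E(C)$. But $E$ is algebraically closed in $E(C)$, so this extension does not change the Galois action on geometric Picard groups. The hypotheses of (F3) therefore still hold over $E(C)$, which is a contradiction.

Hence $Y$ is not ruled. By Propositions 4.3(b) and 4.1, $D_H$ is not polarized over its centre. In particular it is not a Weyl field. This proves Theorem B. ∎

## 7. Proof of Corollary C

Choose coordinates $x_1,\dots,x_n,z_1,\dots,z_r$ on $V$ such that the generator $m_i$ of $M$ shifts $x_i$ by one and fixes the other coordinates. Then $L'=k(z,m_1,\dots,m_n)$ is a polarization of $D'=\operatorname{Frac}(k(V)\rtimes M)$ over $k(z)$, with momenta $\pm m_i^{-1}x_i$. The group $\Gamma$ preserves $k(z)$, $L'$ and $P'=L'+\sum L'x_i$.

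Put $L=(L')^\Gamma$, and choose a transcendence basis $q$ of $L$ over $k(z)^\Gamma$. Choose momenta for $q$ in $P'$ and average them over $\Gamma$. We obtain invariant momenta $p_i$, with $[p_i,p_j]\in L$ and $L'[p]^\Gamma=L[p]$.

In characteristic zero, taking invariants under a finite group commutes with passing from an Ore domain to its skew field [Fa]. Hence
$$\operatorname{Frac}\mathcal K=(D')^\Gamma=\operatorname{Frac}L[p].$$
By (P4), this skew field is polarized over its centre. By the proof of Theorem A, $D(\mathfrak g)$ is not. ∎
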